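# The spectral gap of TASEP on a ring: a proof of the predictions of Gwa–Spohn and Prolhac

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spectral gap of the totally asymmetric simple exclusion process with $N=\rho L$ particles on a ring of $L$ sites is asymptotic to $c_*\sqrt{\rho(1-\rho)}\,L^{-3/2}$, where $c_*=13.018\ldots$ is explicit. The result is uniform as $\min(N,L-N)\to\infty$. We also determine, with algebraic multiplicities, all eigenvalues whose real part is of this order, and we prove Prolhac's uniqueness conjecture for the equation that describes them. No assumption is made on the Bethe roots.

## 1. Introduction

In TASEP on $\mathbb Z/L\mathbb Z$, each of $N$ particles jumps one step to the right at rate one, provided the target site is empty. Let $\mathcal L$ be the generator, and put
$$\rho=N/L,\qquad N_*=\min(N,L-N),\qquad \varepsilon=\sqrt{\rho(1-\rho)}\,L^{-3/2}.$$
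The *spectral gap* is the minimum of $-\operatorname{Re}\lambda$ over the nonzero eigenvalues $\lambda$ of $\mathcal L$. It is the exact exponential rate of convergence to equilibrium.

### Previous results

Following Dhar [4], Gwa and Spohn [7] predicted by the Bethe ansatz that the gap at $\rho=1/2$ is asymptotic to $6.509\ldots L^{-3/2}$. This is a classical derivation of the KPZ dynamical exponent $3/2$. Kim [9] and Golinelli and Mallick [6] extended the calculation to every fixed density.

Prolhac [10] predicted that the eigenvalues with real part of order $L^{-3/2}$ are indexed by pairs of partitions. He expressed each through a saddle point equation and conjectured that this equation has a unique solution in a half-plane.

These calculations follow particular solutions of the Bethe equations. They do not show that none of the exponentially many other solutions gives a slower mode. Recent work on the tilted generator [13] also makes assumptions on the selection of roots.

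The closest rigorous results that I know are the following.

- Schmid and Sly [12] proved that the mixing time is of order $L^2N_*^{-1/2}$. This bounds the gap below by $c\varepsilon$, with an unspecified $c>0$.
- Iwao and Motegi [8] proved that the Bethe equations have the expected number of solutions, using the Riemann surface of [11].
- Scaling limits of the process at times of order $L^{3/2}$ are studied in [1, 2]. The gap concerns the other order of limits, in which time tends to infinity first.

### New results

Define
$$c_*=\max_{u\in\mathbb R}\Big\{\frac{\operatorname{Li}_{5/2}(-e^u)}{\sqrt{2\pi}}+\frac23\operatorname{Im}(2u+2\pi i)^{3/2}\Big\}.$$
This is the constant $2\times 6.509\ldots$ of [6, 7]. Its decimal value is not used in the proofs.

**Theorem 1.** *If $N_*$ is sufficiently large, then $\mathcal L$ has exactly two nonzero eigenvalues in $\{\operatorname{Re}\lambda\ge-16\varepsilon\}$, counted with algebraic multiplicity. They are*
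$$\pm\frac{2\pi i(1-2\rho)}{L}-\varepsilon\big(c_*+O(N_*^{-1/2})\big).$$
*In particular, uniformly in the density,*
$$\operatorname{gap}=\big(c_*+O(N_*^{-1/2})\big)\sqrt{\rho(1-\rho)}\;L^{-3/2}.$$

To describe the further eigenvalues, write $\nu=u+i\tau$ and let $\mathbb S=\{|\tau|\le\pi\}$ and $\mathbb H=\{u>0\}$. In the interior of $\mathbb S$ define
$$f(\nu)=\frac1\pi\int_0^\infty\log(1+e^{\nu-s^2})\,ds=-\frac{\operatorname{Li}_{3/2}(-e^\nu)}{2\sqrt\pi},$$
$$g(\nu)=\frac1\pi\int_0^\infty s^2\log(1+e^{\nu-s^2})\,ds=-\frac{\operatorname{Li}_{5/2}(-e^\nu)}{4\sqrt\pi},$$
$$\zeta_n(\nu)=i\operatorname{sgn}(n)\sqrt{\nu-i\pi n}\qquad(n\text{ odd}),$$
with principal branches. These functions extend continuously to $\mathbb S$ and analytically to $\mathbb H$ (see §4).

A *label* is a pair $A=(P,H)$ of finite sets of odd integers with $|P|=|H|$. The symbol $\sum_{n\in A}$ means the sum over $P$ plus the sum over $H$. Put
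$$\Phi_A=f-\sum_{n\in A}\zeta_n,\qquad \mathcal E_A=-g-\frac13\sum_{n\in A}\zeta_n^3,\qquad m_A=\frac12\Big(\sum_{n\in H}n-\sum_{n\in P}n\Big).$$
The *charge* of $A$ is $\#\{n\in H:n>0\}-\#\{n\in P:n<0\}$. A label is *balanced* if its charge is zero. Through Frobenius coordinates, balanced labels correspond to pairs of partitions. Let $A_\pm=(\{\mp1\},\{\pm1\})$.

**Theorem 2.** *Let $A$ range over the nonempty balanced labels.*

*(a) The function $\Phi_A$ has exactly one zero $\nu_A$ in $\mathbb H$, and this zero is simple.*

*(b) Put $e_A=2^{3/2}\mathcal E_A(\nu_A)$. Then $e_{A_\pm}=c_*\in(0,16)$, and $\operatorname{Re}e_A>16$ for every other $A$. For each $R$, only finitely many $A$ have $\operatorname{Re}e_A\le R$.*

*(c) Let $R>0$ differ from every $\operatorname{Re}e_A$. For $N_*\ge N_0(R)$, the nonzero eigenvalues of $\mathcal L$ in $\{\operatorname{Re}\lambda\ge-R\varepsilon\}$, listed with algebraic multiplicity, are*
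$$\lambda_A=\frac{2\pi i(1-2\rho)m_A}{L}-\varepsilon\big(e_A+O_R(N_*^{-1/2})\big),\qquad \operatorname{Re}e_A<R.$$

Part (a) is the conjecture in [10, §3.1], whose variable is $c=\nu/2\pi$. Theorem 1 is the case $R=16$.

### Method

The Bethe roots of TASEP lie on a Cassini oval. De Gier, Kenyon and Watson [5] used this structure to compute the leading eigenvalue of the five-vertex model. They substitute the consistency equation into the eigenvalue, so that the contribution of a root becomes monotone along the oval. The best roots are then cut out by a circle. Their total contribution is found by potential theory, in terms of the point where circle and oval meet.

We turn this idea into an inequality for *every* eigenvalue (§3). We choose the substitution so that the contribution of a root vanishes to third order on the cutting circle. This makes the inequality accurate on the scale $\varepsilon$. Section 4 solves the limiting problem, and §§5–6 connect it to the finite system.

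Particle–hole symmetry preserves the spectrum and sends $\rho$ to $1-\rho$. Exchanging $P$ and $H$ preserves $\Phi_A$ and $\mathcal E_A$ and reverses $m_A$. We may therefore assume $2\le N\le L/2$. Positive constants $c,C$ never depend on $L$ or $N$.

## 2. Every eigenvalue comes from the Bethe equations

Let $p(z)=z^{L-N}(z-1)^N$. Its only nonzero critical value is $y_c=p(1-\rho)$. A *selection* consists of a number $y\neq0$ and a submultiset $\{z_1,\dots,z_N\}$ of the roots of $p-y$. For a selection put
$$q=(-1)^{N-1}y\prod_j\frac{z_j}{z_j-1},\qquad E=\sum_j(z_j-1).$$
Multiplying the equations $p(z_j)=y$ gives
$$q^N=\Big(\prod_jz_j\Big)^L.\tag{1}$$
A *Bethe solution* is a selection with $q=1$. It is *regular* if $y\ne y_c$ and $dq/dy\neq0$ there.

**Proposition 3.** *The nonzero eigenvalues of $\mathcal L$ are exactly the nonzero values of $E$ at Bethe solutions. If all Bethe solutions with $E=\lambda\neq0$ are regular, their number is the algebraic multiplicity of $\lambda$.*

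The degree count in the proof is similar to that of [8].

*Proof.* Let $W=\{x\in\mathbb Z^N:x_1<\dots<x_N<x_1+L\}$. Let $\mathcal L_q$ be the operator
$$\mathcal L_qF(x)=\sum_{l:\,x+\mathbf e_l\in W}\big(F(x+\mathbf e_l)-F(x)\big)$$
on functions satisfying $F(x_2,\dots,x_N,x_1+L)=qF(x)$. It is a matrix of size $\binom LN$ with entries polynomial in $q$, and $\mathcal L_1=\mathcal L$.

Given a selection, put $F(x)=\det[z_j^{x_l}(1-1/z_j)^l]_{j,l}$. Since $z_j^L(1-1/z_j)^N=y$, this function has the required quasi-periodicity. If $x_{l+1}=x_l+1$, then $F(x+\mathbf e_l)-F(x)$ is a determinant with two equal columns. By quasi-periodicity the difference also vanishes for a blocked jump of $x_N$. Hence $\mathcal L_qF=EF$.

The selections with $y\neq y_c$ form a $\binom LN$-sheeted covering of $\mathbb C\setminus\{0,y_c\}$. It compactifies to a possibly disconnected Riemann surface $\mathcal X$ on which $y,q,E$ are meromorphic. By (1), $q$ is bounded where $y$ is, and so is $E$. As $y\to\infty$ we have $q/y\to(-1)^{N-1}$. So $q$ and $y$ have the same polar divisor, and $q$ has degree $\binom LN$. We claim that
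$$\det(\lambda-\mathcal L_{q_0})=\prod_{\xi\in\mathcal X:\ q(\xi)=q_0}(\lambda-E(\xi)),\tag{2}$$
with points counted with multiplicity.

Both sides are polynomial in $q_0$, so it suffices to take $q_0=(-1)^{N-1}\delta^{-L}$ with $\delta$ small. For $y=t^{-L}$ the roots are $\omega t^{-1}(1+O(t))$ with $\omega^L=1$, where the error is analytic in $t$. For each $N$-set of such $\omega$ we can therefore solve $q=q_0$ with $t=\delta+O(\delta^2)$. Then
$$\delta^{x_1+\dots+x_N}F(x)\to\det[\omega_j^{x_l}]\qquad(\delta\to0).$$
These limits form the $N$th exterior power of the Fourier matrix, which is invertible. For small $\delta$ we have thus found an eigenbasis and the whole fibre over $q_0$. This proves (2).

Now take $q_0=1$. At a point of this fibre with $y=0$, all $z_j$ lie in $\{0,1\}$. By (1) they all equal $1$, so $E=0$. The other points of the fibre give exactly the Bethe solutions, and a regular solution occurs once. ∎

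## 3. Large ovals give fast modes

### Coordinates

Put $\alpha=N/(L-N)\in(0,1]$, so that $\rho=\alpha/(1+\alpha)$, and write
$$z=1+\rho(v-1)=\frac{1+\alpha v}{1+\alpha}.$$
With $Z=y/y_c$, the equation $p(z)=y$ becomes $Q(v)=Z$, where
$$Q(v)=(1+\alpha v)^{L-N}(1-v)^N=e^{N\phi(v)},\qquad \phi(v)=\alpha^{-1}\log(1+\alpha v)+\log(1-v).$$
Write $\phi=h+i\theta$. On the plane cut along $(-\infty,-1/\alpha]\cup[1,\infty)$ define
$$K_j(v)=\int_0^v\frac{t^j\,dt}{(1+\alpha t)(1-t)},\qquad\text{so that}\quad dK_j=-\frac{v^{j-1}}{1+\alpha}\,d\phi .$$
Let
$$k=\operatorname{Re}K_0=\frac1{1+\alpha}\log\Big|\frac{1+\alpha v}{1-v}\Big|.$$
The functions $h$ and $k$ are single-valued and harmonic off $\{1,-1/\alpha\}$, and
$$|1+\alpha v|=e^{\rho h+\alpha k},\qquad|1-v|=e^{\rho h-k}.\tag{3}$$
Since $(1+\alpha v)+\alpha(1-v)=1+\alpha$, the triangle inequality gives
$$k=0\ \Longrightarrow\ h\ge0.\tag{4}$$

Near zero, $\phi=-\frac{1+\alpha}2v^2(1+O(v))$ uniformly in $\alpha$. So there is a conformal coordinate $w=v+O(v^2)$, real on the real axis, with
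$$\phi=-\tfrac{1+\alpha}2w^2.\tag{5}$$
It maps a neighbourhood $\mathcal U$ of $0$ onto $\{|w|<r_0\}$, where $r_0$ is an absolute constant.

**Proposition 4.** *Every Bethe solution with $u:=\log|Z|\ge1$ satisfies*
$$\operatorname{Re}E\le\alpha\rho N^{-3/2}e^{2u/L}\big(C-c\min(u,N)^{5/2}\big).$$
*Consequently, for every $R$ there is a $U$ such that, for $N\ge U$, every Bethe solution with $\operatorname{Re}E\ge-R\varepsilon$ has $\log|Z|\le U$.*

*Proof.* The second statement follows from the first because $\alpha\rho N^{-3/2}=(1+\alpha)^{3/2}\varepsilon$.

**Step 1: a bound independent of the selection.** Define
$$\Psi(k)=\frac{e^{2\alpha k}-\alpha^2e^{-2k}-(1-\alpha^2)}{2\alpha^2(1+\alpha)}-\frac k\alpha,$$
$$B(h)=\frac1{\alpha^2}\Big[\frac{(1+\alpha)e^{-2\rho h}-(1-\alpha)}2+\rho h-\log(1+\alpha)\Big].$$
Then
$$\Psi(0)=\Psi'(0)=0,\qquad \Psi''(k)=\frac{2(e^{2\alpha k}-e^{-2k})}{1+\alpha},\qquad B''(h)=\frac{2e^{-2\rho h}}{1+\alpha}.$$
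Thus $\Psi$ has the sign of $k$, and $\Psi_+=\max(\Psi,0)$ is $C^2$ with locally Lipschitz second derivative.

Insert (3) into the identity $|1+\alpha v|^2-\alpha^2|1-v|^2=1-\alpha^2+2\alpha(1+\alpha)\operatorname{Re}v$. The result is
$$\frac{e^{-2\rho h}}{\alpha\rho}\operatorname{Re}(z-1)-\frac{\log|z|}{\alpha^2}=\Psi(k)-B(h).\tag{6}$$
All roots of $Q=Z$ have $h=u/N$. At a Bethe solution, (1) gives $\sum_j\log|z_j|=0$. Summing (6) over the selected roots therefore gives
$$\frac{e^{-2\rho h}}{\alpha\rho}\operatorname{Re}E\le\sum_{Q(v)=Z}\Psi_+(k(v))-NB(h),\tag{7}$$
where the sum now runs over all $L$ roots.

**Step 2: the corresponding integral.** Let $\Gamma_h$ be the Cassini oval on which $\operatorname{Re}\phi=h$. Set
$$I(h)=\frac1{2\pi}\int_{\Gamma_h}\Psi_+(k)\,d\theta=\frac1{2\pi N}\int_0^{2\pi}\sum_{Q(v)=e^{Nh+it}}\Psi_+(k(v))\,dt.$$
We claim that
$$I(h)-B(h)\le-c\min(h,1)^{5/2}\qquad(h>0).\tag{8}$$

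For $h<0$ the oval has two components. By (4), $k>0$ on the component around $1$ and $k<0$ on the other. On the first, $d\theta/2\pi$ is harmonic measure from $v=1$. With $h$ held constant, the left side of (6) is harmonic inside this component and vanishes at $v=1$. Hence $I=B$ for $h<0$.

The function $\partial_h\Psi_+(k)=-\Psi_+'(k)\operatorname{Re}(1/v)/(1+\alpha)$ is $O(|v|)$ at zero, so it extends continuously there. Hence $I$ is $C^1$, and $I-B$ and its derivative vanish at $h=0$.

For $h>0$ the oval is a Jordan curve. It meets the real axis once to the right of $1$, and once to the left of $-1/\alpha$, where $k<0$. Along it,
$$\partial_\theta k=-\frac{\operatorname{Im}v}{(1+\alpha)|v|^2}.$$
So $\Gamma_h^+=\Gamma_h\cap\{k>0\}$ is either empty or an arc through the right real point, running from $\bar v_0$ to a point $v_0$ in the upper half-plane. Let $a$ and $b$ be the angles at $-1/\alpha$ and at $1$ of the triangle with vertices $-1/\alpha,1,v_0$. If the arc is empty, put $(a,b)=(0,\pi)$. Along the arc, $\arg(1+\alpha v)$ increases by $2a$ and $\arg(1-v)$ increases by $2(\pi-b)$.

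Let $\psi=\log(1-v)-\alpha^{-1}\log(1+\alpha v)$. Direct computation and (3) give
$$\frac{d\psi}{d\phi}=\frac{2-(1-\alpha)v}{(1+\alpha)v},\qquad \Psi''(k)=2e^{-2\rho h}\big(2\operatorname{Re}v-(1-\alpha)|v|^2\big).$$
Since $k$ is harmonic in the conformal coordinates $(h,\theta)$,
$$(\partial_h^2+\partial_\theta^2)\Psi(k)=\frac{\Psi''(k)}{(1+\alpha)^2|v|^2}=B''(h)\operatorname{Re}\frac{d\psi}{d\phi}=B''(h)\,\partial_\theta\operatorname{Im}\psi .$$
The function $\partial_\theta^2\Psi_+(k)$ integrates to zero around $\Gamma_h$. Integrating the last identity over $\Gamma_h^+$ therefore yields
$$(I-B)''(h)=-\frac{B''(h)}\pi\Big(b+\frac a\alpha\Big)\le0.\tag{9}$$

When the arc is nonempty, the triangle satisfies $a\le b$, hence $a<\pi/2$, and
$$\sin a=\alpha\sin b,\qquad\cos a+\alpha\cos b=(1+\alpha)e^{-\rho h}.$$
Thus $a\le\frac\pi2\alpha\min(b,1)$. For $0<h\le1$ we obtain
$$\tfrac12\alpha h\le(1+\alpha)(1-e^{-\rho h})\le\tfrac12(a^2+\alpha b^2)\le2\alpha b^2.$$
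So $b\ge\sqrt h/2$ for $h\le 1$, whether or not the arc is empty. Also $B''\ge e^{-1}$ there. Integrating (9) twice proves (8).

**Step 3: comparing the sum with the integral.** For $h>0$, the roots of $Q=Z$ are equally spaced in $\theta$, with spacing $2\pi/N$. Let $G(\theta)=\Psi_+(k)$. The periodic Euler–Maclaurin formula gives
$$\Big|\sum_{Q(v)=Z}\Psi_+(k(v))-NI(h)\Big|\le CN^{-2}\int_{\Gamma_h^+}|G'''|\,d\theta.\tag{10}$$

On $\Gamma_h^+$ we have $|1-v|\ge e^{-2}$, because $0<h\le|v|+\log|1-v|$. Hence $k\le C$ there. Also $|k|\le C|v|$ near zero. With $\mu=1+1/|v|$, it follows that $k\le C/\mu$ and
$$|\Psi^{(j)}(k)|\le C\mu^{j-3}\qquad(j=1,2,3).$$
For $\eta=1/v$ we have
$$\frac{dK_0}{d\phi}=-\frac\eta{1+\alpha},\qquad\frac{d\eta}{d\phi}=\frac{\eta(\eta+\alpha)(\eta-1)}{1+\alpha}.$$
So $|\partial_\theta^jk|\le C\mu^{2j-1}$ for $j=1,2,3$. The chain rule gives $|G'''|\le C\mu^3$.

The $\theta$-length of $\Gamma_h^+$ is $2(\pi-b)+2a/\alpha\le3\pi$. Outside $\mathcal U$ the function $\mu$ is bounded. Inside $\mathcal U$, by (5), $\phi$ is at most two-to-one and $\mu\le C|\phi|^{-1/2}$. The integral in (10) is therefore at most
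$$C+C\int_{\mathbb R}|h+i\theta|^{-3/2}d\theta\le C(1+h^{-1/2}).$$
For $h=u/N\ge1/N$, the right side of (10) is at most $CN^{-3/2}$. Together with (7) and (8), this proves the proposition. ∎

## 4. The limiting equation

### Estimates for $f$

For $\nu>0$, rescaling the integral gives
$$f(\nu)=\frac{2}{3\pi}\nu^{3/2}+\frac{\nu^{1/2}}\pi\int_0^\infty\log\big(1+e^{-\nu|1-s^2|}\big)\,ds.$$
This formula continues $f$ analytically to $\mathbb H$, and the same rescaling continues $g$. The original integrals remain valid on the boundary of $\mathbb S$ as one-sided limits, because their logarithmic singularities are uniformly integrable.

If $\chi\ge0$ is decreasing and $u>0$, then
$$\frac1\pi\int_0^\infty\chi(|u-s^2|)\,ds=\frac1{2\pi}\int_{-\infty}^u\frac{\chi(|r|)}{\sqrt{u-r}}\,dr\le\frac3{2\pi\sqrt u}\int_0^\infty\chi.\tag{11}$$
To see this, use $\sqrt{u-r}\ge\sqrt u$ for $r<0$, and Chebyshev's inequality for oppositely monotone functions on $(0,u)$. Taking $\chi=\log(1+e^{-r})$ and $\chi=-\log(1-e^{-r})$ gives, for $u>0$,
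$$f(u)\le\frac2{3\pi}u^{3/2}+\frac\pi{8\sqrt u},\qquad\Big|\frac{3\pi f(\nu)}{2\nu^{3/2}}-1\Big|\le\frac{3\pi^2}{8u|\nu|}.\tag{12}$$

The original integral also shows that $f>0$ for $\tau=0$, and that $\operatorname{Im}f>0$ for $0<\tau<\pi$. For $\tau=\pi$ it gives $f<0$ if $u\le0$, and
$$\operatorname{Im}f(u+i\pi)=\sqrt u,\qquad\operatorname{Re}f(u+i\pi)\le\frac2{3\pi}u^{3/2}\qquad(u>0).\tag{13}$$
In particular, $f$ has no zero in $\mathbb S$.

### Shifting labels

For $\nu\in\mathbb H$, associate to a label the set
$$\Sigma_A(\nu)=\{\zeta_n:n\notin H\}\cup\{-\zeta_n:n\in P\}.$$
It can be written as $\{i\sqrt{\nu-i\pi n}:n\in M^+\}\cup\{-i\sqrt{\nu-i\pi n}:n\in M^-\}$. Replacing the sets $M^\pm$ by $M^\pm-2$ defines a label $A'$. The map $A\mapsto A'$ is a bijection that lowers the charge by one. So each of its orbits contains exactly one balanced label. Moreover,
$$\Sigma_A(\nu+2\pi i)=\Sigma_{A'}(\nu),\quad\Phi_A(\nu+2\pi i)=\Phi_{A'}(\nu),\quad\mathcal E_A(\nu+2\pi i)=\mathcal E_{A'}(\nu),\quad m_A=m_{A'}.\tag{14}$$

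The first identity holds by construction. For the empty label, $A'=(\{-1\},\{-1\})$, and the others follow by analytic continuation from
$$f(u+i\pi)-f(u-i\pi)=2i\sqrt u,\qquad g(u+i\pi)-g(u-i\pi)=\tfrac23iu^{3/2}.$$
They then hold for all labels. Indeed, adding a point $\zeta$ to $\Sigma$ contributes $\zeta,\zeta^2,\zeta^3$ to $\Phi,-2\pi im,3\mathcal E$ respectively, and removing it contributes the negatives.

### Zeros in the strip

Put $u_1=4\pi/3$ and
$$X(u,t)=\sqrt{\tfrac12\big(\sqrt{u^2+t^2}-u\big)}.$$
In $\mathbb S$, with $t_n=|\pi n-\tau|$, we have
$$\operatorname{Re}\zeta_n=X(u,t_n),\qquad\operatorname{Im}\zeta_n=\operatorname{sgn}(n)X(-u,t_n).$$
The function $X$ is nonincreasing in $u$ and strictly increasing in $t\ge0$. For $u>0$ it is subadditive in $t$, because $X(u,t)/t=1/(2X(-u,t))$ is decreasing.

On the real line, $\Phi_{A_\pm}(u)=f(u)-2X(u,\pi)$ has positive derivative and tends to $+\infty$. By (12), $f(1)<1$, so $\Phi_{A_\pm}(1)<0$. Hence $\Phi_{A_\pm}$ has exactly one real zero $u_*$, and $u_*>1$.

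**Lemma 5.** *Let $A$ be any label, and suppose that $\Phi_A(\nu)=0$ with $\nu\in\mathbb S$.*

*(i) If $u\le u_1$, then $A=A_\pm$ and $\nu=u_*$.*

*(ii) If $u\ge u_1$, then $\displaystyle\operatorname{Re}\mathcal E_A(\nu)\ge\frac8{15\pi}u^{5/2}-\frac\pi{4\sqrt u}>5.7$.*

*Proof.* (i) By conjugation we may assume $0\le\tau\le\pi$. By (12),
$$\operatorname{Re}f(\nu)\le f(u_1)\le\Big(\frac89+\frac3{32}\Big)\sqrt{u_1}<\sqrt{u_1}.$$
On the other hand, $X(u_1,4\pi)^2=\frac12(\sqrt{10}-1)u_1>u_1$. The real part of the equation and subadditivity therefore force $\sum_{n\in A}t_n<4\pi$.

The smallest values of $t_n$ are
$$t_1=\pi-\tau,\quad t_{-1}=\pi+\tau,\quad t_3=3\pi-\tau,\quad t_{-3}=3\pi+\tau.$$
The multiset of indices of $A$ has even size and contains each index at most twice. It is nonempty, because $f\neq0$. So it is one of
$$\{-1,-1\},\qquad\{1,-1\},\qquad\{1,1\},\qquad\{1,3\}.$$

In the first case $\operatorname{Im}\sum\zeta_n<0\le\operatorname{Im}f$, which is impossible. The same contradiction arises in the second case unless $\tau=0$, and then $A=A_\pm$ and $\nu=u_*$.

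To exclude the last two cases we show that $\operatorname{Im}f\le\operatorname{Im}\zeta_1$. By continuity we may assume $\tau<\pi$. Put $\xi=s^2+\zeta_1^2=s^2-u+i(\pi-\tau)$, so that $1+e^{\nu-s^2}=1-e^{-\xi}$. The quotient
$$\frac{1-e^{-\xi}}\xi=\int_0^1e^{-r\xi}\,dr$$
has negative imaginary part. Both $\arg(1-e^{-\xi})$ and $\arg\xi$ lie in $[0,\pi)$, so $\arg(1-e^{-\xi})<\arg\xi$. Now integrate in $s$, using $\int_0^\infty\log(1+\zeta^2/s^2)\,ds=\pi\zeta$ for $\operatorname{Re}\zeta>0$. This gives the inequality.

In the last two cases the other root must therefore have imaginary part at most $0$. This happens only for $\{1,1\}$ with $\tau=\pi$ and $u\le0$. But then $f<0\le2\zeta_1$, a contradiction.

(ii) Write $x_n=\operatorname{Re}\zeta_n\ge0$. Then $\operatorname{Re}\zeta_n^3=-2x_n^3-3ux_n$ and $\sum_{n\in A}x_n=\operatorname{Re}f$. Hence
$$\operatorname{Re}\mathcal E_A=\frac1\pi\int_0^\infty(u-s^2)\log|1+e^{\nu-s^2}|\,ds+\frac23\sum_{n\in A}x_n^3.$$
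For real $r\ne0$,
$$\big|\log|1+e^{r+i\tau}|-\max(r,0)\big|\le\frac1{e^{|r|}-1}.$$
The main term contributes $8u^{5/2}/(15\pi)$. By (11) with $\chi(r)=r/(e^r-1)$, the error is at most $\pi/(4\sqrt u)$. The resulting bound increases with $u$. At $u_1$ it equals
$$\sqrt{u_1}\Big(\frac{128\pi}{135}-\frac3{16}\Big)>2.046\times2.79>5.7.\qquad∎$$

**Lemma 6.** *We have $c_*=2^{3/2}\mathcal E_{A_\pm}(u_*)$ and $0<\mathcal E_{A_\pm}(u_*)<5.6$.*

*Proof.* Integration by parts gives $g'=f/2$, so $\mathcal E_A'=-\Phi_A/2$. Hence $u_*$ maximizes, over real $u$, the function
$$\mathcal E_{A_\pm}(u)=\tfrac23\operatorname{Im}(u+i\pi)^{3/2}-g(u)=\tfrac43X^3+2uX-g(u),\qquad X=X(u,\pi).$$
This proves the identity. The value at $u=0$ exceeds $\frac43(\pi/2)^{3/2}-1/(4\sqrt\pi)>0$.

For the upper bound, $\log(1+e^r)\ge\max(r,0)$ gives $g(u)\ge\frac2{15\pi}u_+^{5/2}$. So $\mathcal E_{A_\pm}$ is bounded above by $\frac43X^3+2uX-\frac2{15\pi}u_+^{5/2}$. This majorant is concave, since its derivative $X-u_+^{3/2}/(3\pi)$ decreases.

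At $u=4$ we have $X<0.74$, and the derivative is negative. On $u\ge0$ the majorant is therefore at most the value at $0$ of its tangent at $4$. That value is less than
$$\tfrac43(0.74)^3+4(0.74)+\frac{32}{5\pi}<5.6.\qquad∎$$

### Proof of Theorem 2(a)

By (14), any zero in $\mathbb H$ can be shifted into $\mathbb S$. Lemma 5(i) then shows that, for balanced $A$, the only possible zero with $0<u\le u_1$ is $\nu=u_*$ with $A=A_\pm$. This applies also to the empty label.

For $u\ge u_1$ and $\beta=\arg\nu$, the relative error in (12) is at most $\frac{27}{128}\cos\beta$. Consequently
$$f\text{ has no zero in }\mathbb H.\tag{15}$$
Take the branch of $\log f$ on $\mathbb H$ that is real on the real axis. Then $|\arg f|\le\pi$ both in $\mathbb S\cap\mathbb H$ and for $u\ge u_1$.

If $u\ge u_1$ and $\tau\ge3u/4$, then $\beta>0.64$ and $\cos\beta\le4/5$. So
$$\arg f\ge\tfrac32\beta-\arcsin\tfrac{27}{160}>0.96-0.17>\tfrac\pi4.\tag{16}$$
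By (13), $\arg f>\pi/4$ also holds for $\tau=\pi$ and $0<u\le u_1$.

Now let $A$ be nonempty and balanced, and put $S=\sum_{n\in A}\zeta_n$. The label has equally many positive and negative indices. For $n>0>n'$,
$$\zeta_n+\zeta_{n'}=\frac12\int_{\pi n'}^{\pi n}\frac{dt}{\sqrt{\nu-it}}.$$
Thus $S\ne0$ and $|\arg S|<\pi/4$ throughout $\mathbb H$. As $u\to\infty$, we have $S\to0$ and $|f|\to\infty$ uniformly in $\tau$. So for large $T$, all zeros of $\Phi_A=f-S$ in $\mathbb H$ lie in
$$\Omega=\{1<u<T,\ |\tau|<\max(\pi,3u/4)\}.$$

In $\Omega$ they are exactly the zeros of $D=\log f-\log S$, because $|\operatorname{Im}D|<2\pi$. On the boundary of $\Omega$:

- On the upper side $\operatorname{Im}D>0$, by (13) and (16). On the lower side $\operatorname{Im}D<0$, by the conjugate estimates.
- On the right side $\operatorname{Re}D>0$.
- On the left side $\sum_{n\in A}t_n\ge2\pi$, so $\operatorname{Re}S\ge X(1,2\pi)>1>\operatorname{Re}f$. Hence $D\notin[0,\infty)$ there.

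So $D(\partial\Omega)$ winds exactly once around zero. By the argument principle there is exactly one zero, and it is simple. ∎

### Proof of Theorem 2(b)

Shift $\nu_A$ into $\mathbb S$ by (14), and apply Lemmas 5 and 6. The first two assertions follow because $2^{3/2}\cdot5.6<16<2^{3/2}\cdot5.7$.

If $\operatorname{Re}e_A\le R$, then Lemma 5(ii) gives $u\le U(R)$. Each index of the shifted label then satisfies $X(U,t_n)\le f(U)$. This leaves finitely many shifted labels, and each of them determines $A$. ∎

## 5. Ovals with bounded $|Z|$

Write $Z=-e^\nu$ with $\nu\in\mathbb S$, and assume $u\le U$. In this section constants may depend on $U$, and $N$ is large. Put
$$\sigma=\sqrt{\frac2{(1+\alpha)N}},\qquad\text{so that}\quad\alpha\rho\sigma^3=2^{3/2}\varepsilon.$$
In $\mathcal U$ use the coordinate $\zeta=w/\sigma$. By (5), $Q=e^{-\zeta^2}$ there. So the roots in $\mathcal U$ have coordinates exactly $\pm\zeta_n(\nu)$.

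### A reference selection

In the upper half-plane, $\operatorname{Im}\phi=0$ exactly when the triangle $-1/\alpha,1,v$ has base angles $\alpha b$ and $b$ for some $0<b<\pi/(1+\alpha)$. These points form a curve from $0$ to infinity, which is the separating curve used in [5]. Along it $\phi$ is real and $\phi'\ne0$, so $\phi$ increases from $0$ to $\infty$. Parametrize the curve as $v(s)$, with $N\phi=s^2$ and $s>0$.

Let $\gamma$ consist of this curve, its conjugate and $0$, oriented upwards. In $\mathcal U$ it is the line $\operatorname{Re}\zeta=0$. For $|\tau|<\pi$ no root lies on $\gamma$. By continuity from $Z=0$, exactly $N$ roots lie to its right. Call these the *right roots* and the others the *left roots*, and extend the definition to $\tau=\pm\pi$ by continuity. In $\mathcal U$, the right roots are the $\zeta_n$ and the left roots are the $-\zeta_n$.

As in [3, 6], we express sums over right roots by contour integrals. For $F(v)=v$ or $F(v)=\log(1+\alpha v)$, the residue theorem and integration by parts give
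$$\sum_{\text{right}}F(v)-NF(1)=\frac1{2\pi i}\int_\gamma\log(1-Z/Q)\,dF.\tag{17}$$
The arcs at infinity contribute nothing, since $Q$ has degree $L\ge4$. Define
$$J_j=\frac1{2\pi i}\int_\gamma\log(1-Z/Q)\,dK_j=-\frac{\sigma^2}\pi\int_0^\infty s\,\operatorname{Im}\big(v(s)^{j-1}\big)\log(1+e^{\nu-s^2})\,ds.$$
In particular $J_1=0$. Differentiation verifies the identities
$$v=K_0-(1-\alpha)K_1-\alpha K_2,\qquad\log(1+\alpha v)=\alpha(K_0-K_1).\tag{18}$$
For the selection of all right roots we obtain
$$E=\rho(J_0-\alpha J_2),\qquad q=e^{(1+\alpha)J_0}.\tag{19}$$
For the second formula, (17) gives $\sum\log z_j=\alpha J_0$. By (1), the two sides then agree up to a constant $N$th root of unity, and both tend to $1$ as $Z\to0$.

For $\sigma s<r_0$ we have $v(s)=i\sigma s(1+O(\sigma s))$. For larger $s$ we have $|v(s)|\ge c$. The triangle and (3) also give
$$\operatorname{Im}v(s)\le\pi\min(|1-v|,|1+\alpha v|)\le\pi e^{s^2/L}.$$
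So for all $s>0$,
$$-\sigma s\operatorname{Im}\frac1{v(s)}=1+O(\sigma s),\qquad\operatorname{Im}v(s)=\sigma s\big(1+O(\sigma se^{s^2/2})\big).$$
Since $\int_0^\infty(1+s^3)e^{s^2/2}|\log(1+e^{\nu-s^2})|\,ds\le Ce^u$, we conclude that
$$J_0=\sigma\big(f+O(\sigma e^u)\big),\qquad J_2=-\sigma^3\big(g+O(\sigma e^u)\big),\tag{20}$$
uniformly on $\mathbb S\cap\{u\le U\}$.

### Labelled selections

For a label $A=(P,H)$, define the selection $\mathbf z_A(\nu)$ as follows. Start with the right roots, remove those with coordinates $\zeta_n$ for $n\in H$, and add those with coordinates $-\zeta_n$ for $n\in P$. This makes sense on any compact subset of $\mathbb S$ once $N$ is large.

All roots are simple for $\nu\in\mathbb H$, so $\mathbf z_A$ continues analytically to $\mathbb H$. At $\nu=u\pm i\pi$ with $u>0$, only the two roots $\zeta=\pm i\sqrt u$ lie on $\gamma$. Together with the first identity in (14), this gives
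$$\mathbf z_A(\nu+2\pi i)=\mathbf z_{A'}(\nu),\tag{21}$$
first for $\tau=-\pi$ and then by continuation.

**Lemma 7.** *Fix $A$. Uniformly on compact subsets of $\mathbb S$ and on compact subsets of $\mathbb H$, the selection $\mathbf z_A(\nu)$ satisfies*
$$\log q=(1+\alpha)\sigma\big(\Phi_A(\nu)+O(\sigma)\big),$$
$$E=\rho(1-\rho)\log q+\frac{2\pi i(1-2\rho)m_A}L-2^{3/2}\varepsilon\big(\mathcal E_A(\nu)+O(\sigma)\big),$$
*where $\log$ is the principal branch.*

*Proof.* By (14) and (21) it suffices to work in $\mathbb S$. Put
$$T_j=J_j+\sum_{\text{added}}K_j-\sum_{\text{removed}}K_j.$$
Since $z/(z-1)=-\alpha^{-1}e^{(1+\alpha)K_0}$, equations (18) and (19) give
$$q=e^{(1+\alpha)T_0},\qquad E=\rho\big(T_0-(1-\alpha)T_1-\alpha T_2\big).$$
For bounded $\zeta$ we have $K_0=\sigma\zeta+O(\sigma^2)$ and $K_2=\sigma^3\zeta^3/3+O(\sigma^4)$, while $K_1=\sigma^2\zeta^2/2$ exactly. With (20), this gives
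$$T_0=\sigma(\Phi_A+O(\sigma)),\qquad T_1=-i\pi\sigma^2m_A,\qquad T_2=\sigma^3(\mathcal E_A+O(\sigma)).$$
Substitution proves the lemma. ∎

**Lemma 8.** *For large $N$, every Bethe solution with $\log|Z|\le U$ equals $\mathbf z_A(\nu)$, with $A$ in a finite set of labels and $\nu$ in a compact subset of $\mathbb S$. Both sets depend only on $U$.*

*Proof.* We first establish three facts about the roots.

1. *Right roots have $k\ge-C\sigma$, and left roots have $k\le C\sigma$.* For $u\le0$ this holds with $C=0$, by (4) and continuity from $Z=0$. For $0<h\le1$ we have $|\partial_hk|\le1/|v|\le Ch^{-1/2}$. So as $u$ increases from $0$ to $U$ at fixed $\tau$, the value of $k$ at a root changes by $O(\sigma)$.

2. *A root with $|k|\le1$ has $|v|\le C(|k|+\sigma)$.* Computing $|1+\alpha v|^2+\alpha|1-v|^2$ by (3) gives
$$1+\alpha|v|^2=e^{2\rho h}\big(1+\alpha\Psi'(k)\big).$$
Here $0\le\Psi'(k)\le Ck^2$ and $e^{2\rho h}\le1+C\alpha/N$.

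3. *For fixed $C_0$, the roots with $|v|\le C_0\sigma$ have coordinates $\pm\zeta_n$ with $|i\pi n-\nu|\le4C_0^2$.* This follows from $|w|\le2|v|$ near zero. So there are boundedly many such roots, and if there is one, then $\nu$ is bounded.

A Bethe solution is obtained from the right roots by removing some of them and adding equally many left roots. Taking the modulus of $q=1$ and using (19) and (20) gives
$$\sum_{\text{removed}}k+\sum_{\text{added}}(-k)=\operatorname{Re}J_0=O(\sigma).$$
By facts 1–3, the negative terms on the left are $O(\sigma)$ and boundedly many. Hence every term is $O(\sigma)$. By facts 2 and 3, all removed and added roots have bounded indices. If there is at least one such root, then $\nu$ is bounded too.

It remains to exclude the selection of all right roots. The function $f$ has no zero in $\mathbb S$, and $e^{-\nu}f(\nu)\to1/(2\sqrt\pi)$ as $u\to-\infty$. So $|f|\ge ce^u$ on $\mathbb S\cap\{u\le U\}$. For large $N$, (20) gives $0<|(1+\alpha)J_0|<2\pi$, and therefore $q\neq1$. ∎

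## 6. Proof of Theorem 2(c)

**Existence.** Consider the finitely many nonempty balanced labels with $\operatorname{Re}e_A<R$. Around each $\nu_A$ fix a small closed disc in $\mathbb H$.

By Theorem 2(a), Lemma 7 and Rouché's theorem, for large $N$ the function $\log q(\mathbf z_A(\nu))$ has exactly one zero in this disc. The zero is simple and lies within $O(\sigma)$ of $\nu_A$. It gives a regular Bethe solution. By Lemma 7, the value of $E$ there has the form stated for $\lambda_A$. Since $0<\operatorname{Re}e_A<R$, this value is nonzero and has real part greater than $-R\varepsilon$.

These solutions are distinct. If two coincided, their parameters would differ by $2\pi ij$ for some integer $j$, and by (21) their labels would differ by $j$ shifts. Both labels are balanced, so $j=0$ and the labels are equal.

**Exhaustion.** Suppose that along a sequence of pairs $(L,N)$ with $N\to\infty$ there is a further Bethe solution with $\operatorname{Re}E\ge-R\varepsilon$. By Proposition 4 and Lemma 8, along a subsequence it equals $\mathbf z_{\tilde A}(\nu)$ with a fixed label $\tilde A$ and with $\nu\to\nu_0\in\mathbb S$. Lemma 7 gives
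$$\Phi_{\tilde A}(\nu_0)=0,\qquad2^{3/2}\operatorname{Re}\mathcal E_{\tilde A}(\nu_0)\le R.$$

By Lemma 5(i), $\nu_0\in\mathbb H$. Use (14) and (21) to shift $\tilde A$ to the balanced label $A$ in its orbit. By (15), $A$ is nonempty. By Theorem 2(a), the shifted parameters converge to $\nu_A$. Thus $\operatorname{Re}e_A\le R$, and the inequality is strict by the choice of $R$.

The further solution therefore eventually lies in the disc around $\nu_A$. So it is the solution already constructed there, a contradiction.

The constructed solutions are thus all the Bethe solutions with $\operatorname{Re}E\ge-R\varepsilon$, and they are all regular. Proposition 3 identifies their values of $E$ with the nonzero eigenvalues in this half-plane, counted with algebraic multiplicity. This proves Theorem 2, and with it Theorem 1. ∎
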